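\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\mate}{\perp\!\!\!\perp}
\newcommand{\hatC}{\hat{\mathbb C}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Matings of almost all unicritical polynomials of degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge3$. We show that for almost every pair of polynomials $z^d+c_1$ and $z^d+c_2$, with respect to harmonic measure on the Multibrot set, the geometric mating exists if and only if $c_1$ and $c_2$ are not in conjugate limbs. We also construct self-matings and self-mixings of almost all such polynomials in the symmetry locus of bicritical rational maps. The main step is an a priori bound for postcritically finite matings which does not depend on the length of their critical orbits.
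\end{abstract}
\maketitle

\section{Introduction}

The topological mating of two monic polynomials $f_1,f_2$ of degree $d$ is obtained by gluing their filled Julia sets along opposite external angles. A rational map conjugate to it, conformally on the interiors of the filled Julia sets, is a \emph{geometric mating} $f_1\mate f_2$. For $f_\nu(z)=z^d+c_\nu$ this map is bicritical. It cannot exist if $c_1$ and $\bar c_2$ lie in the same limb of the Multibrot set $\mathcal M_d$, since then external rays form a loop. Our first main theorem says that this is almost surely the only obstruction.

\begin{theorem}\label{mthm1}
Let $d\ge3$. For almost every $(c_1,c_2)\in\partial\mathcal M_d\times\partial\mathcal M_d$ with respect to harmonic measure, $z^d+c_1$ and $z^d+c_2$ have a geometric mating if and only if $c_1$ and $c_2$ are not in conjugate limbs.
\end{theorem}

Koch, Lindsey and Sharland \cite{KLS} propose to describe the symmetry locus of bicritical maps by matings and \emph{mixings}. A mixing is a rational map which differs from a mating but has the same second iterate. They define mixings for postcritically finite polynomials, and ask when and how they can be constructed. We obtain self-mixings for a set of full measure.

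\begin{theorem}\label{mthm2}
Let $d\ge3$. For almost every $c\in\partial\mathcal M_d$ whose limb is not its own conjugate, $f(z)=z^d+c$ has a geometric self-mating $R$ which commutes with $\mu(z)=1/z$. Thus $\mu\circ R$ is a mixing. There is a continuous surjection $\mathbb R/\mathbb Z\to\hatC$ which semiconjugates $t\mapsto dt$ to $R$ and $t\mapsto-dt$ to $\mu\circ R$.
\end{theorem}

We do not prove these statements for $d=2$. The obstacle is a single Euler characteristic count, in Lemma~\ref{l:four}, which is an equality for Latt\`es maps of type $(2,2,2,2)$.

Our starting point is the following classical result.

\begin{known}[Rees, Shishikura, Tan \cite{Ta,Sh}]
Two postcritically finite polynomials $z^d+c_1$ and $z^d+c_2$ which are not in conjugate limbs have a geometric mating.
\end{known}

The question of how far this extends is as old as the theorem; see \cite{Mi,Q,Ju}. Geometric matings have been constructed for geometrically finite polynomials \cite{HT}, for Siegel polynomials of bounded type \cite{YZ,FZ}, and for large classes of quadratic polynomials paired with the basilica \cite{AY,Du}. In each of these results one of the polynomials is postcritically finite or has a non-repelling cycle, so the pairs treated form a null set. For a typical pair the Julia set of the mating is the whole sphere and both critical orbits are dense.

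Our strategy is to approximate by postcritically finite matings $R_n$. The difficulty is that the complex structures of the $R_n$ might diverge in Teichm\"uller space. Let $\Sigma_k$ be the sphere of $R_n$, punctured at a fixed point and at the first $k$ points of each critical value orbit. The equator of the mating determines a triangulation $T_k$ of $\Sigma_k$. Write $|g|_k$ for the intersection number of a curve $g$ with $T_k$, and $\ell_k(g)$ for its hyperbolic length. Typical pairs and their approximations are defined in Section~\ref{s:top}.

\begin{theorem}\label{mthm3}
Let $d\ge3$ and fix a typical pair, not in conjugate limbs. There is $k_0$ such that for all $n,k\ge k_0$ and every essential simple closed curve $g$ in $\Sigma_k$,
\[
|g|_k\le e^{k^{1/4}}\ell_k(g).
\]
Moreover, each edge of $T_k$ has length at most $e^{k^{1/4}}$ outside the cusps.
\end{theorem}

The proof rests on two facts. First, a long simple arc which does not spiral much becomes shorter under pullback, even when the lengths of all its lifts are added. Second, the complex structure of $R_n$ cannot spiral much. For a single postcritically finite map, pullback of curves has been studied in connection with the curve attractor conjecture; see \cite{BDP,WZ}, and \cite{KP} for the effect of forgetting punctures. Here the estimates must survive as the number of punctures grows.

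We borrow several ideas. The shadow and porosity arguments of Section~\ref{s:top} are modelled on \cite{PR,Sm}. The count in Section~\ref{s:twist} combines the pullback of disks from the Levy--Rees--Tan theory \cite{Ta} with Hofbauer's decomposition of orbits \cite{Ho}. The recursion for short curves is that of Douady and Hubbard \cite{DH}.

Section~\ref{s:top} constructs the topological mating, and Section~\ref{s:approx} transfers its expansion to the approximations. The two facts above are proved in Sections~\ref{s:collapse} and~\ref{s:twist}, and are combined in Section~\ref{s:bounds} to give Theorem~\ref{mthm3}. Theorems~\ref{mthm1} and~\ref{mthm2} follow in Section~\ref{s:limit}. Throughout, $C$ and $c$ are positive constants which may depend on $d$ and on the pair, and may change from line to line.

\section{The topological mating of a typical pair}\label{s:top}

Let $\theta_1$ and $\theta_2$ be external angles of $c_1$ and $\bar c_2$. Harmonic measure corresponds to Lebesgue measure on these angles. We write $|t|$ for the distance from $t\in\mathbb R/\mathbb Z$ to $0$.

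\begin{definition}
The pair $(\theta_1,\theta_2)$ is \emph{typical} if the following hold for $\nu,\nu'\in\{1,2\}$.
\begin{itemize}
\item[(T0)] The parameter ray of angle $\theta_\nu$ lands at a polynomial whose cycles are all repelling, whose Julia set is locally connected, and whose dynamic ray of angle $\theta_\nu$ lands at the critical value.
\item[(T1)] $|d^a\theta_\nu|\ge(a+2)^{-C}$, and $|d^a\theta_\nu-d^b\theta_{\nu'}|\ge(a+b+2)^{-C}$ if $(a,\nu)\ne(b,\nu')$.
\item[(T2)] If $L\ge\Lambda(a):=C\log^C(a+3)$, then $|d^{a+i}\theta_\nu|\le L^{-1/2}$ for some $i\in[L/4,L/2]$.
\item[(T3)] $\sum_{a=1}^n\lambda(a)^2\le Cn$, where $\lambda(a)=\max_{\nu,\nu'}\log_d(1/|d^a\theta_\nu-\theta_{\nu'}|)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:typical}
Almost every pair is typical, and $(\theta,-\theta)$ is typical for almost every $\theta$.
\end{lemma}

\begin{proof}
For (T0) see \cite{GS,Sm,Ki}. Multiplication by a nonzero integer preserves Lebesgue measure, so (T1) follows from the Borel--Cantelli lemma. By considering disjoint blocks of digits, we see that (T2) fails for given $a$ and large $L$ with probability at most $\exp(-L^{1/3})$, and Borel--Cantelli applies again.

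For (T3), let $n\le a\le2n$. By (T1) we may truncate $\lambda(a)$ at $C\log n$. Up to a bounded error, it then depends only on the first $C\log n$ digits and on the $C\log n$ digits after place $a$. Given the former, these variables are $C\log n$-dependent and have bounded fourth moments. By Chebyshev's inequality, the sum of their squares exceeds $Cn$ with probability $O(\log n/n)$. This is summable over powers of $2$.
\end{proof}

From now on we fix a typical pair, not in conjugate limbs. Let $\theta^{(n)}_\nu$ be the multiple of $d^{-n}$ nearest to $\theta_\nu$. For large $n$ these angles define Misiurewicz polynomials in the same limbs. Their geometric mating is our approximation $R_n$.

\subsection{Ray classes}
A \emph{$\nu$-leaf} is a pair of angles whose rays land together for the polynomial of angle $\theta_\nu$. Its length is the distance between the two angles, and it is \emph{degenerate} if they coincide. It is \emph{long} if its length exceeds $1/(2d)$. Otherwise multiplication by $d$ multiplies its length by $d$. The ray of angle $0$ lands alone, so leaves near $0$ are not long. Hence a leaf with endpoint $s$ has length at most $C|s|$.

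The preimages of $\theta_\nu$ cut the circle into $d$ sectors. If a long $\nu$-leaf lies in a closed sector, then the shorter arc spanned by its image contains $\theta_\nu$. We give this image \emph{age} $0$, and let the age increase by one at each step until the leaf is long again. Thus a $\nu$-leaf of age $b$ and length $\ell$ has both endpoints within $\ell$ of $d^b\theta_\nu$.

Every $\nu$-leaf lies in a closed sector, provided that $\theta_\nu$ lands alone. In any case this is true along the orbit of a leaf at the critical value. Part (ii) below, applied to such a leaf, shows that $\theta_\nu$ does land alone.

\begin{lemma}\label{l:age}
\begin{enumerate}
\item[(i)] If a $\nu'$-leaf of age $b$ has an endpoint within $d^{-L}$ of $d^a\theta_\nu$, and $L\ge\Lambda(a)$, then $(b,\nu')=(a,\nu)$ or $b\ge2L$.
\item[(ii)] Any leaf with an endpoint within $d^{-L}$ of $d^a\theta_\nu$ has length at most $d^{\Lambda(a+L)+2-L}$.
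\item[(iii)] Any leaf with an endpoint within $d^{-L}$ of a multiple of $d^{-h}$, where $h\le L/2$, has length at most $Cd^{-L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $i$ from (T2). The $i$th image of the leaf lies within $CL^{-1/2}$ of $0$. So its age $b'$ satisfies $|d^{b'}\theta_{\nu'}|\le CL^{-1/2}$, and $b'\ge L^c$ by (T1). Going back $u=\min(b',i)$ steps gives
\[
|d^{b'-u}\theta_{\nu'}-d^{a+i-u}\theta_\nu|\le2d^{-u}.
\]
If the two terms have the same indices, then $(b,\nu')=(a,\nu)$. Otherwise (T1) gives $a+L+b'\ge\exp(cL^c)$. We may enlarge the constant in $\Lambda$, and then $b'\ge3L$ and $b=b'-i\ge2L$.

(ii) A longer leaf would be long at some time $i\le L-\Lambda(a+L)-1$. Its next image has age $0$ and contradicts (i).

(iii) The $h$th image lies within $Cd^{h-L}$ of $0$. For large $L$ it cannot have an age $b\le h$, by (T1). So no earlier image is long.
\end{proof}

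\begin{proposition}\label{p:sphere}
The ray classes are finite trees of uniformly bounded diameter.
\end{proposition}

\begin{proof}
Only finitely many rays land at each point (see \cite[\S3]{PM}). It therefore suffices to bound the length of an \emph{alternating sequence}: a sequence of angles in which consecutive pairs are nondegenerate leaves of alternating kinds.

Consider two consecutive leaves of such a sequence. They never degenerate. Indeed, when one degenerates the common endpoint is some $\theta_\nu$. By Lemma~\ref{l:age}(ii) the other has then degenerated too, which contradicts (T1). So both leaves have ages from some time $i_*$ on.

Suppose one has age $b\ge\Lambda(0)$ at time $i$. At time $i-b$ the common endpoint is within $d^{-b}$ of some $\theta_\nu$. If $i-b\ge i_*$, then the other leaf has age at least $2b$ at that time, by Lemma~\ref{l:age}(i). Repeating this, we go back in time by steps which at least double, until we pass $i_*$. The last step is bounded in terms of the two leaves, so $i$ is bounded too. Hence the ages are eventually less than $\Lambda(0)$. The lengths are then bounded below by a uniform constant. By Lemma~\ref{l:age}(ii), the endpoints stay a uniform distance from $\theta_1$ and $\theta_2$.

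Thus there is one $n$ such that some image of every alternating sequence has the same itineraries for the sectors of $\theta^{(n)}_\nu$ as for those of $\theta_\nu$. For a Misiurewicz polynomial, rays with the same itinerary land together. So this image is an alternating sequence for $R_n$. The ray classes of $R_n$ are trees, and they have bounded cardinality. To see the latter, recall that pullbacks of small disks by $R_n$ have bounded degree. Hence, for every $i$, the angles of a class are covered by a bounded number of arcs of length $d^{-i}$.
\end{proof}

By a theorem of Epstein \cite[\S4]{PM}, when the ray classes are uniformly bounded trees, the topological mating is a branched covering $F$ of a sphere $S$. Let $\gamma\colon\mathbb R/\mathbb Z\to S$ be the quotient map, and fix a round metric on $S$.

A \emph{chain} of $N$ arcs is a path in $S$ obtained by concatenating the restrictions of $\gamma$ to $N$ arcs of the circle. It has \emph{level} $L$ if these arcs have length at most $d^{-L}$. Each junction is made by a bounded number of leaves, so repeated use of Lemma~\ref{l:age} gives the following.

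\begin{corollary}\label{c:isolated}
Let $L\ge C_N\Lambda(a)$. Suppose that $t$ is within $d^{-L/3}$ of $d^a\theta_\nu$, or is a multiple of $d^{-h}$ with $h\le L/3$. If a chain of $N$ arcs and level $L$ joins $\gamma(s)$ to $\gamma(t)$, then $|s-t|\le d^{-L/4}$.
\end{corollary}

\subsection{Expansion}
Fix a large integer $l_0$. For $y\in S$, choose disjoint arcs of length at most $d^{-l_0}$ centered at the angles in $\gamma^{-1}(y)$. For each $\nu$, sort them into \emph{$\nu$-groups} according to the landing points of their centers. The graph whose vertices are the groups and whose edges are the arcs is a tree, which we call a \emph{cluster}. Choose a Jordan domain $U\ni y$ so small that the cluster covers $\gamma^{-1}(U)$, and every $\nu$-leaf in $\gamma^{-1}(U)$ has its endpoints in one $\nu$-group. Finitely many such domains cover $S$. So there is $\rho>0$ such that each ball $B(y,2\rho)$ lies in one of them, say $U(y)$.

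Each $\nu$-group lifts to $d$ groups, one for each sector, except that we merge the lifts of a $\nu$-group which contains $\theta_\nu$. So a cluster lifts to $d$ copies of itself unless it contains $\theta_1$ or $\theta_2$; we call this event a \emph{hit}. Let $U_n(x)$ be the component of $F^{-n}(U(F^nx))$ containing $x$. By connectedness, $\gamma^{-1}(U_n(x))$ is covered by a single lifted cluster.

We say that $n$ is a \emph{good time} for $x$ if at most one hit occurs during this pullback. In that case $U_n(x)$ is a Jordan domain on which $F^n$ has degree at most $d$. Any two of its points are joined by a chain of $N_1$ arcs and level $n+l_0$, where $N_1$ does not depend on $l_0$.

\begin{lemma}\label{l:good}
If $l_0$ is large, then for all $x$ and $j$, at most $j/20$ of the times $1,\dots,j$ are not good for $x$.
\end{lemma}

\begin{proof}
Say that $i$ \emph{shadows} $n\in[i,j]$ if a chain of $N_1$ arcs and level $n-i+l_0$ joins $F^ix$ to a critical value. The times shadowed by $i$ form an interval $H_i$ beginning at $i$. For large $l_0$ two hits cannot be simultaneous, so a time which is not good lies in two shadows.

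If $n\in H_i\cap H_{i+a}$ with $a\ge1$, then $n-i-a+l_0\le4\lambda(a)$ by Corollary~\ref{c:isolated}. So the number of times in $H_i$ which lie in a later shadow is at most
\[
\sum_{a\le|H_i|,\ 4\lambda(a)\ge l_0}4\lambda(a)\le\frac{C}{l_0}|H_i|,
\]
by (T3). The remaining parts of the intervals $H_i$ are disjoint. Hence $\sum|H_i|\le2j$, and at most $2Cj/l_0$ times lie in two shadows.
\end{proof}

\begin{lemma}\label{l:chain}
For large $j$, every chain $\sigma$ of at most $e^{cj}$ arcs and level $j$ lies in the first of three Jordan domains $V_1\subset V_2\subset V_3$ with the following property. Any two points of $V_i$ are joined by a chain of $N_1$ arcs and level $j/10$, which lies in $V_{i+1}$ if $i<3$, and has level $j/3$ if $i=1$.
\end{lemma}

\begin{proof}
Call a path \emph{$n$-large} if its image under $F^n$ has diameter at least $\rho$. Choose $h$ so that chains of $N_1$ arcs and level $h$ have diameter less than $\rho/10$.

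An $n$-large path has two disjoint subpaths whose images under $F^n$ have diameter at least $\rho/3$. For each of them, let $n'\ge n+h$ be the first time which is good for one of its points, say $x$. The subpath is $n'$-large. Otherwise it would lie in $U_{n'}(x)$, and $\diam F^n(U_{n'}(x))\le\rho/10$.

If $\sigma$ were $n$-large for some $n\le j/2$, we could repeat this construction up to time $9j/10$. The paths along one branch have a common point, so by Lemma~\ref{l:good} every branch has at least $j/(10h)$ generations. Each path obtained contains a whole arc of $\sigma$. For small $c$ this is too many arcs. So $\sigma\subset U_n(x)$ for $x\in\sigma$ and every good time $n\le j/2$. Take $V_1,V_2,V_3$ from good times in $[0.4j,0.5j]$, $[0.25j,0.35j]$ and $[0.1j,0.2j]$.
\end{proof}

\section{Expansion for the postcritically finite approximations}\label{s:approx}

In Sections~\ref{s:approx}--\ref{s:bounds} we fix large integers $n$ and $k$, and write $R=R_n$. Constants do not depend on $n$ or $k$. Let $P_a\subset\hatC$ consist of the points with angles $0$ and $d^b\theta^{(n)}_\nu$, for $0\le b<a$, and put $\Sigma_a=\hatC\setminus P_a$. The point of angle $0$ is a fixed point $\beta$. We use only indices $a\le4k$, and we set
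\[
K=8\min(k,n)+1\ge|P_a|,\qquad j=\lceil(\log K)^{C_0}\rceil,
\]
where $C_0$ is a large constant.

The angle $d^b\theta_\nu^{(n)}$ is a multiple of $d^{b-n}$, and is within $d^{b-n}$ of $d^b\theta_\nu$. With (T1), this shows that distinct marked angles are at least $K^{-C}$ apart. It also shows that an angle with $b\le j$ occurs only once in the two orbits. In particular no critical point is postcritical, and the ray class of each marked angle is a single ray.

Collapse these rays in the formal mating, so that the equator becomes a polygon through the marked points. Triangulating each hemisphere by a fan defines $T_a$, up to isotopy. Give $T_a$ the piecewise equilateral metric. For a path $\sigma$ in $\Sigma_a$, let $\|\sigma\|$ be the infimum of the lengths of the paths homotopic to it with fixed endpoints.

\begin{proposition}\label{p:expand}
For $0\le i\le j$, the dual graph of $R^{-i}(T_{a+i})$ can be moved by a homotopy in $\Sigma_a$ so that every path $\sigma$ of $L$ edges in it satisfies
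\[
\|\sigma\|\le K^CL,\qquad\text{and}\qquad\|\sigma\|\le K^C(1+e^{-cj}L)\quad\text{if }i=j.
\]
\end{proposition}

\begin{proof}
The covering $R^i\colon(\hatC,P_a)\to(\hatC,P_{a+i})$ is determined up to isotopy by the cyclic order of the marked angles and their preimages. This order does not change when we move $d^b\theta^{(n)}_\nu$ to $d^b\theta_\nu$ for $b<i$ in the target. So we may compute with $F^i$ on $S$. Here collapsing the ray classes is a homotopy equivalence away from the marked rays. We perturb chains slightly to avoid the marked points.

A chain of $N$ arcs has $\|\cdot\|\le CKN$. Move all vertices of the dual graph of $T_{a+i}$ to one point of the equator, so that each edge becomes a chain of at most $CK$ arcs. Its lifts are chains of at most $CK$ arcs and level $i$. This proves the first bound.

Now let $i=j$. Cut $\sigma$ into chains of at most $e^{cj}$ arcs, and apply Lemma~\ref{l:chain} to each. By Corollary~\ref{c:isolated} and the choice of $j$, the disk $V_3$ contains at most one marked point. So each piece is homotopic either to a chain of $N_1$ arcs, or to two such chains joined by some number of small turns around the marked point. In both cases $\|\cdot\|\le CK$.
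\end{proof}

Lengths of lifted paths will always be measured after this homotopy. If $g$ is an essential simple closed curve, then any loop freely homotopic to $g^r$ has length at least $r|g|_a/K^C$. This follows by counting crossings with the curves which surround the edges of $T_a$. Let $r\to\infty$ and iterate Proposition~\ref{p:expand}. We find that for all $i\ge0$, a component $g'$ of $R^{-i}(g)$ satisfies
\begin{equation}\label{e:curves}
|g'|_a\le K^C\,2^{-i/j}\deg(g'\to g)\,|g|_{a+i}.
\end{equation}

\section{Long arcs without large spirals collapse under pullback}\label{s:collapse}

The \emph{word} of an arc is the sequence of edges of the triangulation which it crosses, with the directions of crossing. Proposition~\ref{p:expand} says that each lift of a long arc is short. There are $d^j$ lifts, however, and we need to control their sum.

\begin{proposition}\label{p:collapse}
Fix $C_1$, and let $K$ be large. Let $e$ be an embedded arc in $\Sigma_{a+j}$, with arbitrary endpoints, whose word is reduced, has length $X$ and contains no $m$th power. If $\log X\ge K^{1/100}\log m$, then the lifts $e'$ of $e$ under $R^j$ satisfy
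\[
\sum_{e'}\|e'\|\le K^{-C_1}X.
\]
\end{proposition}

For the rest of the section we suppose that this fails. Let $\delta\approx K^{-10^{-4}}$ and $Z\approx(mKd^j)^{C}$ be powers of $2$, with $C$ large, and put $\kappa=K^{-C_1}$.

We will use two elementary facts. Neighboring strands of $e$ stop being parallel only at a vertex of the triangulation or at an end of $e$. Hence $e$ has at most $CKt$ different subwords of length $t$. Similarly, let $I$ be an interval of consecutive crossings on an edge. The arcs of first return to $I$ form at most $CK$ bands of parallel arcs. So the $h$th return to $I$ is a piecewise isometry with at most $CKh$ pieces, where distance is measured by counting crossings.

\subsection{A range of scales without cancellation}
Number the crossings $1,\dots,X$ along $e$, and refer to this number as \emph{time}. Let $\Omega$ be the set of lifts of $e$. For an interval $H\subset\mathbb Z$, let $v(H)\in\mathbb R^\Omega$ list the values of $\|\cdot\|$ on the lifts of the subarc $H\cap[1,X]$. This is subadditive in $H$. Define a function on $\mathbb Z\times\Omega$ by
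\[
f_L(x)=\frac{v([x-L,x+L])}{2L}.
\]
Then $\|f_L\|_1\ge\kappa X$. For $L\ge Z$, Proposition~\ref{p:expand} gives $\|f_L\|_\infty\le\kappa/K^2$.

Given $L$, call $(x,\omega)$ \emph{erased} if $x$ lies in a time interval, of length between $LZ$ and $LZ^6$, over which the lift $\omega$ returns to the same lifted edge and forms a null-homotopic loop in $\Sigma_a$.

\begin{lemma}\label{l:stable}
There is $L\in[Z,X/Z^{10}]$ such that $f=f_L$ has the following properties.
\begin{enumerate}
\item[(i)] Some translate $\tilde f$ of $f_{LZ^7}$ satisfies $\|f-\tilde f\|_1\le\delta^{14}\|f\|_1$.
\item[(ii)] The sum of $f$ over the erased pairs is at most $\delta^{14}\|f\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=\kappa d^{-j}$, $\psi(t)=(t+t_0)\log(1+t/t_0)$ and $\Psi(f)=\sum\psi(f)$. Then $\psi'\ge1$, $\psi''=1/(t+t_0)$, and $t\le\psi(t)\le Cjt$ on $[0,1]$. By subadditivity $f_{LZ^7}\le\bar f$, where $\bar f$ is an average of translates of $f_L$. So
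\[
\kappa X\le\Psi(f_{LZ^7})\le\Psi(\bar f)\le\Psi(f_L)\le Cjd^jX.
\]
The hypothesis on $X$ leaves room for more than $Cj\delta^{-30}$ successive multiplications of $L$ by $Z^7$. Hence for some $L$ we have $\Psi(f_{LZ^7})\ge(1-\delta^{30})\Psi(f)$.

Since $\psi'\ge1$, it follows that $\|\bar f-f_{LZ^7}\|_1\le Cj\delta^{30}\|f\|_1$. By Taylor's formula, one of the translates $f'$ of $f$ satisfies
\[
\sum\frac{(f'-\bar f)^2}{f'+\bar f+t_0}\le2\bigl(\Psi(f)-\Psi(\bar f)\bigr)\le Cj\delta^{30}\|f\|_1.
\]
The Cauchy--Schwarz inequality now gives (i).

For (ii), choose on each lift a disjoint family of the intervals in question which carries at least half of the erased mass. These loops can be deleted without changing homotopy classes. On each remaining interval $H$ we have $v_\omega(H)\le\sum_{x\in H}f(x,\omega)+K^CL$. Allowing for the loops cut by the two ends of a window of length $2LZ^7$, we get
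\[
\|f_{LZ^7}\|_1\le\|f\|_1-\tfrac12(\text{erased mass})+K^Cd^jX/Z.
\]
Since $\|f_{LZ^7}\|_1\ge(1-Cj\delta^{30})\|f\|_1$, this proves (ii).
\end{proof}

Let $\epsilon_0$ be a small absolute constant. Call a crossing $x$ \emph{regular} if both $\|f(x)-\tilde f(x)\|_1$ and the erased part of $\|f(x)\|_1$ are at most $\epsilon_0\|f(x)\|_1$.

Sort the crossings by the subword of radius $LZ^2$ around them, up to reversal. Within one class, $f(x)$ is a single function $\xi$ on the lifts of the central edge. We discard three kinds of classes: those with more than a fraction $\delta^{11}$ of irregular crossings, those with $\|\xi\|_1<\kappa/4$, and those with fewer than $2X/(LZ^3)$ crossings. Together with the times near the ends of $e$, they carry less than half of $\|f\|_1$. So some class remains. It is an interval on its edge, apart from at most $2LZ^2$ crossings near the ends of $e$, which we also declare irregular.

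We have found an interval $I$ of consecutive crossings with the following properties.
\begin{itemize}
\item $|I|$ is a power of $2$, $|I|\ge X/(LZ^3)$, and at most $\delta^{10}|I|$ of its points are irregular.
\item The regular points of $I$ have the same vector $\xi$, and $\|\xi\|_1\ge K^2\|\xi\|_\infty/4$.
\item Any two regular points of $I$ are at least $LZ$ apart in time.
\end{itemize}
The last property holds because the word has no $m$th power and no subword equal to its own reverse.

\subsection{Four loops}

\begin{lemma}\label{l:four}
There do not exist regular points $p<q$ in $I$ such that the first returns of $p$ and $q$ to $[p,q]$, both forward and backward, are all regular and all occur within time $LZ^5$.
\end{lemma}

\begin{proof}
Regard the segment $[p,q]$ as the only vertex of a planar ribbon graph whose edges are these return arcs. There are $b=3$ or $b=4$ edges, so there are $b+1$ faces and $2b$ corners. At two of the corners, namely $p$ and $q$, the boundary of the face continues along $e$. Every face has at least one of the other $2b-2$ corners, because $e$ contains no closed curve. So four faces have exactly one of them. Each of these four is bounded by a subarc of $e$, closed up along $[p,q]$. Call them \emph{special}.

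The function $\tilde f$ varies by at most $K^Cd^j/Z^2$ in $\ell^1(\Omega)$ over time $LZ^5$. Since the ends of each edge are regular, its monodromy changes $\xi$ by at most $3\epsilon_0\|\xi\|_1$ in $\ell^1$.

Lift the ribbon graph by $R^j$. For $t>0$, take the subgraph spanned by the vertices where $\xi>t$. Let $N$ be its number of vertices, $u$ its number of components, and $B$ the number of half-edges missing at its vertices. By Euler's formula its regular neighborhood has at least $(b-1)N-B+2u$ boundary curves. At most $2u+K$ of these cut off a point of $P_a$ from their component. The others are null-homotopic in $\Sigma_a$.

At most $B$ boundary curves fail to cover a face, and at most $(b-3)N$ cover a face which is not special. Since $R$ is bicritical, a curve which covers a face does so with degree $1$ or with degree at least $d$. So at most $4N/d$ of them cover special faces with degree greater than $1$. The number of null-homotopic lifts of special faces of degree $1$ is therefore at least
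\begin{equation}\label{e:euler}
\Bigl(2-\frac4d\Bigr)N-2B-K\ \ge\ \frac23N-2B-K.
\end{equation}
Each of them erases a pair $(x,\omega)$ with $f(x,\omega)>t$, where $x$ is the regular point at which that special face begins. Integrating over $0<t<\|\xi\|_\infty$ gives
\[
\tfrac23\|\xi\|_1\le C\epsilon_0\|\xi\|_1+K\|\xi\|_\infty,
\]
which is false.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:collapse}]
Call a dyadic subinterval $J$ of $I$ \emph{clean} if $|J|\ge|I|/Z$ and at most $\delta^5|J|$ of its points are irregular. By the maximal inequality, for all but $\delta^5|I|$ points of $I$, every dyadic interval of size at least $|I|/Z$ containing the point is clean. Divide each $J$ into $1/\delta$ equal \emph{cells}, and put $r=\delta^{-1/4}$.

\emph{Step 1: returns to a clean interval move slowly.} List the points of a clean $J$ in order of time. Cut the list at irregular points and at time gaps exceeding $LZ^5$. This leaves at most $3\delta^5|J|$ stretches. By Lemma~\ref{l:four}, in every block of consecutive terms of a stretch, the first or the last term is the minimum or the maximum. Removing such terms one at a time, we partition the stretch into four monotone subsequences. Each of these changes cell at most $1/\delta$ times.

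So for all but $C\delta^4|J|$ points $p$, the next term $p^+$ of its subsequence exists and lies in the same cell. Each step of the list lies between $p$ and $p^+$ for at most four points $p$. In particular:
\begin{itemize}
\item[($*$)] all but $C|J|/r$ points of $J$ return to their own cell within $r$ returns to $J$.
\end{itemize}

\emph{Step 2: most points lie in a spiral.} Let $\pi_s$ be the proportion of points of $I$ which do not come back to their dyadic interval of size $\delta^s|I|$ within $r^s$ returns to $I$. By Step 1, $\pi_{s+1}\le4\pi_s+C/r$. Take the least $s$ with $\delta^{s-1}r^s\le K^{-2}$. It is bounded independently of $K$, so $\pi_s$ is small.

Put $W=|I|/(K^2r^s)$. Most points $p$ then have three properties. All dyadic intervals about $p$ of size at least $|I|/Z$ are clean. All strands within distance $W$ of $p$ stay parallel for $r^s$ returns. Within these returns, $p$ comes back to distance at most $\delta W$ from itself. Fix such a $p$.

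During these returns, $p$ cannot come back within distance $W$ in the opposite direction, since the word of that subarc would equal its own reverse. Let $p+\tau$ be the first return within distance $W/2$. The subarc from $p$ to $p+\tau$ and the segment between these points form a Jordan curve. To come closer to $p$, the arc $e$ would first have to cross this segment in the opposite direction. Therefore $|\tau|\le\delta W$. The same word is repeated until the strand has drifted by $W$, so $|\tau|\ge W/m$.

\emph{Step 3: a spiral moves quickly at its own scale.} Let $J$ be the dyadic interval about $p$ of size approximately $\delta^{-1/2}|\tau|$. It is clean. Successive returns to $J$ move steadily by $\tau$ or by $-\tau$ until they leave $J$, and the cells of $J$ are shorter than $|\tau|$. So at most $Cr\delta^{1/2}|J|$ points return to their own cell within $r$ returns. This contradicts ($*$).
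\end{proof}

\section{Bounding short curves and twists}\label{s:twist}

Put $D=k^{1/4}$. In this section and the next we assume that
\begin{equation}\label{e:H}
|g|_a\le e^{a^{1/4}}\ell_a(g)\quad\text{for all }a>k\text{ and all essential simple closed curves }g.
\end{equation}
Set $l=\lceil D^{1/2}\rceil$.

\subsection{Counting disjoint lifts}

\begin{lemma}\label{l:count}
Let $2k\le a\le4k-l$. Consider a family of \emph{lineages} $g_0,\dots,g_l$. Here $g_{i+1}$ is a component of $R^{-1}(g_i)$, the curve $g_0$ is a simple closed curve in $\Sigma_{a+l}$, and $g_l$ is essential in $\Sigma_a$. Suppose all the curves which occur are pairwise disjoint up to isotopy in $\Sigma_a$, and satisfy $|g_i|_a\le e^{CD}$. Then at most $\exp(D^{0.3})$ of the lineages begin with any given curve.
\end{lemma}

\begin{proof}
If a curve is inessential in $\Sigma_{a-l}$, it bounds a disk containing at most one critical value of $R^l$. Its lifts at each later time bound disjoint disks, so at most $K$ of them are essential. Up to a factor $k^C$, it thus suffices to count initial segments of lineages whose curves are all essential in $\Sigma_{a-l}$.

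The \emph{inside} of a curve is the side not containing $\beta$. Its \emph{type} is the number of critical values inside. Curves of type $0$ or $2$ lift with degree $1$. For a curve of type $0$ or $1$, the insides of the lifts are the components of the preimage of the inside.

\emph{Step 1. Either no segment has type $1$ followed later by type $2$, or no segment has type $2$ followed later by type $1$.}

Suppose $h_0,\dots,h_r$ are consecutive, $h_0$ has type $1$, and $h_r$ is the first of type $2$. Write $g\prec_bh$ if $g$ is essential in $\Sigma_b$ and the points of $P_b$ inside $g$ form a proper subset of those inside $h$. By disjointness, every curve $g$ of type $1$ in a segment satisfies $g\prec_{a-l}h_r$.

Next, if $g'\prec_bh_{i+1}$ and $b<a$, then the preceding curve $g=R(g')$ satisfies $g\prec_{b+1}h_i$. Indeed, $g$ is essential in $\Sigma_{b+1}$. If it could be isotoped off the inside of $h_i$, then $g'$ could be isotoped off the inside of $h_{i+1}$. Finally, $g\prec_bh_0$ implies $g\prec_bh_r$. So every curve which precedes a curve of type $1$ is $\prec_b$ one of $h_0,\dots,h_{r-1}$, for some $b\le a$. It cannot have type $2$.

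Each segment therefore splits into a part without type $2$ and a part without type $1$. From a given curve there are at most $K$ parts of the first kind of each length, because their last curves have disjoint insides. It remains to count parts along which all degrees are $1$.

\emph{Step 2.} Let $N=\lceil\sqrt l\rceil$. The curves which are essential in $\Sigma_N$ fall into at most $CN$ isotopy classes there. For each class, take a closed annulus in $\Sigma_N$ bounded by its two extreme curves. Attach to each curve $g$ of the class a copy $A(g)$ of this annulus which contains $g$, moving it by an isotopy of $\Sigma_a$. If $g$ is inessential in $\Sigma_N$, let $A(g)$ be a disk bounded by $g$ containing at most one point of $P_N$.

Let $A=A(g)$ be an annulus and let $i\ge1$. We claim that at most two lineages of length $i$ start at $g$, pull $A$ back univalently, and end in the class of $g$. Three such pullbacks would be nested, and the middle one would be isotopic in $\Sigma_a$ to an essential subannulus of $A$. Repeating this pullback, we would get a lift of $g$ of degree $1$, under an iterate of order between $k/2$ and $k$, which is essential in $\Sigma_N$. This contradicts \eqref{e:curves}, since $k/j$ is much larger than $D$.

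\emph{Step 3.} Cut a part of degree $1$ into blocks as follows. Starting at $g$, pull back $A(g)$ along the lineage. Suppose that after $i$ steps the pullback contains, for the first time, a critical value $v$ with $R^i(v)\notin P_N$. End the block there. Then $i\ge N$, and the block is determined by $i$ and $v$.

Suppose this never happens. If $A(g)$ is a disk, there are at most $K$ ways to finish. If $A(g)$ is an annulus, end the block one step after the last visit to the class of $g$. By Step 2 there are at most $2d$ such blocks of each length, and this class is not used again.

There are at most $l/N+CN$ blocks. So the total count is at most $k^C(Cl)^{C\sqrt l}\le\exp(D^{0.3})$.
\end{proof}

\subsection{Weights which pull back}
For curves $g$ in $\Sigma_{a+1}$ and $h$ in $\Sigma_a$, let $\mathsf T(g,h)$ be the entry of Thurston's matrix. It is the sum of $1/\deg$ over the components of $R^{-1}(g)$ isotopic to $h$.

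\begin{lemma}\label{l:weights}
Let $b\in\{2k,3k\}$ and $E\ge1$. For $k<a\le b+k$, let $w_a\ge0$ be a function on the essential simple closed curves of $\Sigma_a$. Suppose that:
\begin{itemize}
\item[(W1)] at most $k^C$ curves have $w_a(g)\ne0$, and these satisfy $w_a(g),\,|g|_a\le e^{CD}$;
\item[(W2)] $w_a(h)\le E+\sum_g\mathsf T(g,h)\,w_{a+1}(g)$;
\item[(W3)] for $a'\ge a$, $w_a(h)\le E+\sum w_{a'}(g)$, summed over the $g$ isotopic to $h$ in $\Sigma_a$;
\item[(W4)] if $w_a(g)$ and $w_a(h)$ both exceed $E\max(|g|_a/|h|_a,|h|_a/|g|_a)$, then $g$ and $h$ are disjoint.
\end{itemize}
Then $w_a\le E\exp(CD^{0.9})$ for $k<a\le b$.
\end{lemma}

\begin{proof}
Put $\epsilon=D^{-0.1}$ and
\[
\Phi(a)=\max_g\bigl(\log(w_a(g)/E)+\epsilon\log|g|_a\bigr).
\]
We show that $\Phi(a)\ge C_2D^{0.9}$ implies $\Phi(a+l)>\Phi(a)+1$, when $a\ge b$ and $C_2$ is large. Since $\Phi\le CD$ and $k/l$ is much larger than $D$, this forces $\Phi(b)<C_2D^{0.9}$. The lemma then follows from (W3).

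Suppose instead that $\Phi(a+l)\le\Phi(a)+1$. Let $h$ realize $\Phi(a)$ and put $m=w_a(h)$, so that $m\ge E\exp(D^{0.9})$. Let $Q=k^{Cl}$. Apply (W2) $l$ times, each time discarding the curves of weight less than $m/Q$. For a suitable constant in $Q$ we obtain
\begin{equation}\label{e:sum}
\frac m2\le\sum\frac{w_{a+l}(g_0)}{\deg(g_l\to g_0)},
\end{equation}
summed over lineages with $g_l$ isotopic to $h$ and $w_{a+l-i}(g_i)\ge m/Q$ for all $i$.

By (W3), each such $g_i$ is isotopic in $\Sigma_{a+l-i}$ to a curve $\hat g$ with $w_{a+l}(\hat g)\ge m/Q^2$. By \eqref{e:curves} and the bound on $\Phi(a+l)$,
\[
Q^{-C}|h|_a\le|\hat g|_{a+l}\le Q^{C/\epsilon}|h|_a.
\]
Here $\log Q^{C/\epsilon}\le CD^{0.6}\log k$. So (W4) shows that all the curves $\hat g$ are disjoint, and Lemma~\ref{l:count} applies. The sum \eqref{e:sum} therefore has at most $k^C\exp(D^{0.3})$ terms.

Take its largest term, and let $\Delta$ be the degree in it. Then $w_{a+l}(g_0)\ge\Delta m\exp(-2D^{0.3})$. Also $|g_0|_{a+l}\ge2^{l/j}|h|_a/(K^C\Delta)$, by \eqref{e:curves}. Hence
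\[
\Phi(a+l)\ge\Phi(a)+cD^{0.4}/j-3D^{0.3}>\Phi(a)+1,
\]
a contradiction.
\end{proof}

\begin{corollary}\label{c:short}
For $k\le a\le3k$, all closed geodesics of $\Sigma_a$ have length at least $1/M$, where $M=\exp(CD^{0.9})$.
\end{corollary}

\begin{proof}
We use \cite[Theorem 7.1]{DH}. If $p$ points are removed from a hyperbolic surface and $h$ is a simple closed geodesic, then $1/\ell(h)\le C(p+1)+\sum1/\ell(\tilde h)$. The sum is over the geodesics $\tilde h$ of the punctured surface which have length less than $1/2$ and are homotopic to $h$.

Let $w_a=1/\ell_a$ on geodesics shorter than $1/2$, and $w_a=0$ otherwise. Applied to $R^{-1}(\Sigma_{a+1})\subset\Sigma_a$ and to $\Sigma_{a'}\subset\Sigma_a$, the inequality gives (W2) and (W3) with $E=k^C$. Conditions (W1) and (W4) follow from \eqref{e:H} and the collar lemma. Apply Lemma~\ref{l:weights} with $b=3k$, and use the inequality once more for $a=k$.
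\end{proof}

The \emph{length} of an arc between punctures will mean the hyperbolic length of its part outside the cusp regions bounded by horocycles of length $1$. The complement of these regions in $\Sigma_a$ has diameter at most $k^C$. Subdividing the Delaunay decomposition of the cusps, we get an ideal triangulation $\Gamma_a$ whose edges have length at most $k^C$. Applying \eqref{e:H} to the curves which surround these edges gives
\begin{equation}\label{e:start}
i(\Gamma_a,T_a)\le k^Ce^{a^{1/4}}\qquad(k<a\le3k).
\end{equation}
By the Schwarz lemma, lifts of edges of $\Gamma_a$ under $R^i$ have length at most $k^C$ in $\Sigma_{a-i}$. This includes detours around unmarked vertices, as all local degrees are at most $d$. Also, geodesics of lengths $\ell$ and $\ell'$ meet at most $CM^2\ell\ell'$ times.

If two simple arcs between punctures cross a curve $g$, lift them to arcs crossing the annular cover of $g$. The algebraic intersection number of the lifts is the relative \emph{twist} $\tw_g$. Up to bounded errors it is well defined, additive, and at most the geometric intersection number of the arcs. So it is defined for systems of disjoint arcs, and likewise for curves.

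\begin{corollary}\label{c:twist}
For $k<a\le2k$ and all $g$, we have $|\tw_g(T_a,\Gamma_a)|\le\exp(CD^{0.9})$.
\end{corollary}

\begin{proof}
By Lackenby and Yazdi \cite{LY}, two ideal triangulations $T,T'$ are related by $O(|\chi|^3\log(i(T,T')+2))$ moves. Each move is a flip, or a power of a Dehn twist about a curve which meets each edge of the current triangulation at most three times. So we can pass from $T_{a'}$ to $\Gamma_{a'}$ in $k^C$ moves. Let the twists be about the curves $g_s$, with exponents $m_s$.

Take $a'=a+1$ and lift each triangulation by $R$. In each lift choose disjoint arcs joining up the points of $P_a$, each following an edge path with at most $CK$ edges. We follow their twist about a curve $h$ of $\Sigma_a$. A flip changes it by at most $k^C$. At the same cost we may assume that $d$ divides $m_s$, and then the twist about $g_s$ lifts to a multitwist about $R^{-1}(g_s)$. If $h$ is disjoint from this multicurve, the change is $m_s\mathsf T(g_s,h)+O(1)$. If $h$ crosses it, the change is at most $k^C$, since the arcs meet the multicurve at most $k^C$ times both before and after the move.

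The first system of arcs meets $T_a$ at most $k^C$ times, and the last meets $\Gamma_a$ at most $k^CM^2$ times. Hence
\[
\tw_h(T_a,\Gamma_a)=\sum_sm_s\mathsf T(g_s,h)+O(k^CM^2).
\]
The same argument applies with the identity in place of $R$, for any $a'\ge a$. It expresses $\tw_h(T_a,\Gamma_a)$, with the same error, as the sum of the $m_s$ for which $g_s$ is isotopic to $h$ in $\Sigma_a$.

Let $w_a(g)=|\tw_g(T_a,\Gamma_a)|$ when this exceeds the error term, and $w_a(g)=0$ otherwise. The two formulas, including the case $a'=a$ of the second, give (W2), (W3) and the count in (W1), with $E=k^CM^2$. If $w_a(g)\neq0$, an edge of $\Gamma_a$ repeats the word of $g$ about $w_a(g)$ times. So \eqref{e:start} gives the rest of (W1).

Finally, suppose $g$ and $h$ cross. Behrstock's inequality \cite{Be}, whose constant is universal \cite{Ma}, says that one of $\tw_g(h,\Gamma_a)$ and $\tw_h(g,\Gamma_a)$ is bounded. If it is the first, then $|\tw_g(T_a,h)|\ge w_a(g)-C$, and so $|h|_a\ge(w_a(g)-C)|g|_a$. This gives (W4). Apply Lemma~\ref{l:weights} with $b=2k$.
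\end{proof}

\section{A priori bounds}\label{s:bounds}

We continue to assume \eqref{e:H}. Let $r=\lceil C_3D^{0.9}\rceil$ with $C_3$ large. For $0\le i\le r$, consider the graph $G_i=R^{-ij}(\Gamma_{k+rj})$ in the sphere marked at $P_a$, where $a=k+(r-i)j$. It has at most $Q=CKd^{rj}$ edges.

Isotope $T_a$ so that each of its edges crosses $G_i$ as few times as its homotopy class allows. This can be done for all edges at once, by the usual exchange argument for shortest arcs (see \cite{CE}). The edges of $G_i$ then have reduced words. Let $X_i$ be the total number of crossings.

\begin{lemma}\label{l:nopower}
For $i<r$, the word of an edge of $G_i$ contains no $m$th power, where $m=\exp(CjD^{0.9})$.
\end{lemma}

\begin{proof}
Otherwise the edge spirals $m$ times around a simple closed curve $g$. This curve is essential, since an edge of $T_a$ ending at a puncture could be unwound. Let $\alpha$ be a simple edge path in $G_i$ which joins marked points on opposite sides of $g$, and meets no other marked point. Its length is at most $k^CQ$.

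In the annular cover of $g$, let $t$ be a lift of an edge of $T_a$ which crosses the spiral. Keep a signed count of its crossings with a lift of $\alpha$ which crosses the annulus. By Corollary~\ref{c:twist}, the total is at most $Q\exp(CD^{0.9})$ in absolute value. The count changes by one for each turn of the spiral; say it increases. Then it decreases by more than $Q+1$ either before or after the spiral.

So there is a subarc of $t$ there which has both ends on the same edge of $\alpha$, and which winds $-u$ times when closed up along that edge, where $1\le u\le Q$. There is a disjoint subarc of $t$, with both ends on the spiral, which winds $u$ times. Replace both by paths running alongside the respective edges. This keeps the homotopy class of $t$ and reduces its number of crossings, a contradiction.
\end{proof}

\begin{lemma}\label{l:halve}
For $i<r$ we have $X_{i+1}\le\frac12X_i+\exp(D^{0.99})$.
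\end{lemma}

\begin{proof}
Let $a$ be the index belonging to $G_{i+1}$. We first check that
\begin{equation}\label{e:cross}
X_{i+1}\le K^C\Bigl(Q+\sum\|e'\|\Bigr),
\end{equation}
where $e'$ runs over the lifts of the edges of $G_i$. There is a self-map of $\Sigma_a$, homotopic to the identity, which sends each $e'$ to a path of equilateral length at most $\|e'\|+K^C$. The curve surrounding an edge of $T_a$ has an annular neighborhood of definite width. Among its parallel copies, choose one which meets the image of $G_{i+1}$ at most the average number of times. Its preimage has a component homotopic to it. This component bounds a disk containing two marked points. We can join them inside the disk, crossing each piece of $G_{i+1}$ there at most once. This proves \eqref{e:cross}.

Now choose $C_1$ larger than the exponent in \eqref{e:cross}. By Lemma~\ref{l:nopower}, Proposition~\ref{p:collapse} applies to each edge of $G_i$ with at least $\exp(D^{0.95})$ crossings. These edges contribute at most $X_i/2$. The remaining terms contribute at most $K^CQ\exp(D^{0.95})$, by Proposition~\ref{p:expand}.
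\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm3}]
Fix $n$. The surface $\Sigma_k$ does not depend on $k$ once $k\ge n$, so the theorem holds for all sufficiently large $k$. We use downward induction on $k$, and so we may assume \eqref{e:H}. Since $(k+rj)^{1/4}\le D+1$, Lemma~\ref{l:halve} and \eqref{e:start} give
\[
X_r\le2^{-r}k^Ce^{D}+2\exp(D^{0.99}).
\]
The triangles of $G_r$ have perimeter at most $k^C$ in $\Sigma_k$. So each edge of $T_k$ has length at most $k^C(X_r+1)$, and $|g|_k\le k^CM^2(X_r+1)\ell_k(g)$ for every $g$. If $C_3$ is large, then $k^CM^2(X_r+1)\le e^D$. Every step required only that $k$ and $n$ exceed a constant depending on the typical pair.
\end{proof}

\section{Geometric matings and mixings}\label{s:limit}

Normalize $R_n$ so that its critical points are $0$ and $\infty$, and $\beta=1$. By Theorem~\ref{mthm3}, for each $k\ge k_0$ the marked surfaces $\Sigma_k$ stay in a compact subset of Teichm\"uller space as $n\to\infty$. So do their preimages under $R_n$. Along a subsequence they all converge, and $R_n$ converges to a bicritical map $R$ of degree $d$.

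We now write $\Sigma_k$ for the limiting surfaces, and let $j$ be an arbitrary large integer. We may assume that for each $d$-adic angle $t$, the point of angle $t$ for $R_n$ converges to a point $\zeta(t)$. As $\beta$ is not postcritical for $R$, the map $\zeta$ sends the multiples of $d^{-j}$ bijectively onto $R^{-j}(\beta)$.

For $x,y\in S$, write $x\approx_jy$ if they are joined by a chain of level $j$ with at most $\exp(C\sqrt j)$ arcs. By Lemma~\ref{l:chain} they are then joined by a chain of $N_1$ arcs and level $j/3$. Theorem~\ref{mthm3} converts paths in $\Sigma_j$ into chains, up to turns around the punctures. The number of arcs is at most $\exp(Cj^{1/4})$ times the length outside the cusps, and there is a similar bound in the other direction. The coverings $R^j$ and $F^j$ have the same combinatorics. Therefore:
\begin{itemize}
\item[($\dagger$)] for multiples $s,t$ of $d^{-j}$, we have $\gamma(s)\approx_j\gamma(t)$ if and only if $\zeta(s)$ and $\zeta(t)$ are joined by a lift under $R^j$ of a path of length at most $\exp(C\sqrt j)$ in $\Sigma_j$.
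\end{itemize}

\begin{lemma}\label{l:semi}
There is a continuous surjection $h\colon\hatC\to S$ with connected fibers such that $h\circ R=F\circ h$ and $h\circ\zeta=\gamma$.
\end{lemma}

\begin{proof}
For $z\in\hatC$, join $R^j(z)$ to $\beta$ by a path of length at most $j^C$ outside the cusps of $\Sigma_j$. Lift it from $z$. The lift ends at some $\zeta(t)$, and we put $h_j(z)=\gamma(t)$. By ($\dagger$), other choices give points which are $\approx_jh_j(z)$, and so do all points sufficiently near $z$.

Each preimage of $\beta$ under $R$ is joined to $\beta$, along the equator, by a path of length at most $\exp(Cj^{1/4})$. So ($\dagger$) also gives $h_{j+1}(z)\approx_jh_j(z)$. Hence $h_{j'}(z)\approx_jh_j(z)$ for $j\le j'\le3j$. By Lemma~\ref{l:chain} and downward induction on $j$, the same holds for all $j'\ge j$, with a uniform constant. Thus $h_j$ converges uniformly to a continuous map $h$, and $h(z)\approx_jh_j(z)$. The two identities follow from the construction, and the second shows that $h$ is onto.

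Suppose $h(z)=h(z')$. Then $h_j(z)\approx_jh_j(z')$. By ($\dagger$), $z$ and $z'$ are joined by a lift of a path of length at most $\exp(C\sqrt j)$. By ($\dagger$) again, every point $y$ of this lift has $h(y)\approx_jh(z)$. A Hausdorff limit of these lifts is a continuum in the fiber which joins $z$ to $z'$.
\end{proof}

\begin{lemma}\label{l:injective}
The map $h$ is a homeomorphism.
\end{lemma}

\begin{proof}
Let $x\in S$. By Lemma~\ref{l:good} there are a domain $U$ of our finite cover, a disk $B\Subset U$, and infinitely many good times $i$ with $U(F^ix)=U$ and $F^ix\in B$. The domains $U_i=U_i(x)$ shrink to $x$. Put $B_i=U_i\cap F^{-i}(B)$. Passing to a subsequence, we may assume that each $B_i$ contains the closure of the next domain.

The map $R^i\colon h^{-1}(U_i)\to h^{-1}(U)$ is proper, and its target is connected. Counting preimages of a point $\zeta(t)$ shows that its degree is at most $d$. So the extremal distance from $h^{-1}(B_i)$ to $\partial h^{-1}(U_i)$ is at least $1/d$ times that from $h^{-1}(B)$ to $\partial h^{-1}(U)$, which is a positive constant. By the series law, the continuum $h^{-1}(x)$ is at infinite extremal distance from the complement of a neighborhood of itself. It is therefore a point.
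\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm1}]
By Lemma~\ref{l:typical} we may assume that the pair is typical. If the limbs are conjugate, then a ray class contains a loop, and the topological mating is not defined on a sphere \cite[Proposition 4.12]{PM}. Otherwise $h$ conjugates $R$ to the topological mating $F$, by Lemmas~\ref{l:semi} and~\ref{l:injective}. The filled Julia sets have empty interior, so $R$ is a geometric mating.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm2}]
By Lemma~\ref{l:typical}, our construction applies to $(\theta,-\theta)$ for almost every $\theta$ in the limbs under consideration. Each $R_n$ is then a self-mating. The map $t\mapsto-t$ induces an orientation preserving involution which commutes with $R_n$, fixes $\beta$ and exchanges the critical points. By Thurston rigidity \cite{DH}, it is isotopic relative to the postcritical set to a M\"obius map commuting with $R_n$. This map must be $\mu(z)=1/z$, and by lifting the isotopy we see that the two agree on all iterated preimages of $\beta$.

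In the limit, $\mu$ commutes with $R$ and $\zeta(-t)=\mu(\zeta(t))$. So $\mu\circ R\ne R$ and $(\mu\circ R)^2=R^2$. The required semiconjugacy is $h^{-1}\circ\gamma$.
\end{proof}

We close with the case which our argument leaves open.

\begin{question}
Do Theorems~\ref{mthm1} and~\ref{mthm2} hold for $d=2$? The coefficient $2-4/d$ in \eqref{e:euler} then vanishes. One would have to exclude arcs whose four special loops lift with degree $2$ at almost every scale, as they do for straight lines on a pillowcase.
\end{question}

\end{document}
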